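\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\EE}{\mathbb E}
\newcommand{\err}{\mathfrak e}
\newcommand{\mm}{\mathbf m}
\newcommand{\sU}{\mathsf U}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{assu}{Main Assumption}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Fluctuations and Lifetime of the Periodic Oscillation\\ of an Adiabatic Piston}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A flat piston of mass $M$ divides a planar container into two chambers, each holding finitely many ideal gas particles. For ergodic chambers, Wright proved that on the time scale $M^{1/2}$ the slow variables converge in probability to the oscillation predicted by Neishtadt and Sinai. He left the size of the deviations open. We determine it when the ends of the container are dispersing. Up to any time $N\ge M^{1/2}$, the deviations have exact order $\min\{1,N^{3/2}(\log M)^{1/2}/M\}$. Thus the averaged motion is valid up to time $N$ if and only if $N=o(M^{2/3}(\log M)^{-1/3})$. On the time scale $M^{1/2}$ the deviations have order $M^{-1/4}(\log M)^{1/2}$. We also prove functional central limit theorems, with explicit coefficients, that cover the whole lifetime of the approximation.
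\end{abstract}

\section{Introduction}

An averaged equation replaces a great many collisions by their mean effect. Once it is known to hold in a limit, two questions remain. How large is its error, and for how long can it be used? We answer both for a heavy flat piston between two gases whose chambers have dispersing ends.

The rest of this section reviews earlier work and explains the scales that appear. Section~\ref{s:res} states the results. Section~\ref{s:prep} collects the estimates that we need, and Section~\ref{s:proof} deduces the results from them. The central estimate is proved in Section~\ref{s:shadow}.

\subsection{The adiabatic piston}

Sinai~\cite{Si} and Neishtadt and Sinai~\cite{NS} found the averaged motion of a piston of mass $M\gg1$ that is struck by finitely many particles of bounded energy. It is a periodic oscillation, with period of order $M^{1/2}$. In one dimension, Wright~\cite{W} and Gorelyshev and Neishtadt~\cite{GN} showed that the error on this time scale is $\cO(M^{-1/2})$. The main theorem of~\cite{W}, also published in~\cite{W2}, treats ergodic chambers in two and three dimensions. It gives convergence in probability on the time scale $M^{1/2}$, without a rate. Following Chernov and Dolgopyat~\cite{CD1}, Wright poses the size of the deviations as an open problem. We know of no later rate for this model. We solve the problem for a class of Wright's planar containers and any fixed number of particles, and we find the exact time scale up to which his conclusion remains true.

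The closest rigorous work is~\cite{CD2}, which treats a heavy disk and one light particle in a dispersing billiard with finite horizon. Fluctuations in smooth fully coupled systems are studied in~\cite{Do}, billiards with prescribed motion of the scatterers in~\cite{SYZ}, and a piston in a gas of very many particles in~\cite{CLS}.

A flat piston always has long free flights along its face. In a fixed periodic Lorentz gas such flights lead to the normalization $\sqrt{t\log t}$. This was predicted by Bleher~\cite{Bl} and proved by Sz\'asz and Varj\'u~\cite{SV}; see also~\cite{CD3}. On heuristic and numerical grounds, Brown, Ott and Grebogi~\cite{BOG} predicted the corresponding logarithm in the error of the adiabatic invariant of one externally driven particle.

We borrow several ideas. The separate treatment of long flights, with estimates showing that they do not cluster, follows~\cite{SV,CD3}. The comparison of perturbed and unperturbed dynamics by shadowing is used in~\cite{Do,CD2}. We carry out that comparison through a boundary value problem for the whole coupled system, so that mixing and growth estimates are needed only for one particle and a fixed piston. These we take from~\cite{CM,DZ1,DZ2}.

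\subsection{Physical motivation for the results}

Let $\eps=M^{-1/2}$. A particle moving at an angle $1/m$ to the face of the piston spends a time of order $m$ without delivering its share of the pressure. Flights longer than $m$ occur at a rate of order $m^{-2}$. The momentum delivered up to time $t$ should therefore fluctuate by $\sqrt{t\log t}$, and the adiabatic invariants by $\eps\sqrt{t\log t}$. The frequency of the oscillation depends on these invariants. After $\eps t$ periods the phase should be wrong by $\eps^2t^{3/2}\sqrt{\log t}$, which is of order one when $t\approx M^{2/3}(\log M)^{-1/3}$.

\section{Statement of the main results}\label{s:res}

\subsection{Description of the model}

The container is a rectangle of height $\ell$ from which finitely many scatterers have been removed. It consists of the empty \emph{tube} $[0,1]\times[0,\ell]$ and of two rectangular \emph{caps}, one at each end, which contain the scatterers. Reflecting a cap repeatedly in its three flat walls fills a vertical strip with an array of scatterers of period $2\ell$.

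\begin{assu}
For each cap, the array consists of disjoint compact convex sets whose boundaries are $C^3$ and have positive curvature. Every straight line that meets the open strip passes through the interior of one of them.
\end{assu}

For example, take sufficiently many disks of a common radius in $(\sqrt3\ell/2,\ell)$, centered alternately on the two long walls at horizontal spacing $\sqrt3\ell$. Let the first disk touch the tube, and let the end wall pass through the center of the last. By Sinai's theorem, containers satisfying our assumption satisfy the ergodicity assumption of~\cite{W}.

The piston is the segment $\{Q\}\times[0,\ell]$. It has mass $M=\eps^{-2}$ and velocity $\eps W$, and it rebounds elastically at $Q=0,1$. There are $n$ point particles of unit mass, at least one on each side. They collide elastically with the container and the piston, and not with each other.

Particle $j$ has position $q_j$, velocity $v_j$, speed $s_j$ and energy $E_j=s_j^2/2$. The superscript $\perp$ denotes the component normal to the piston. For a particle on the left put $\varsigma_j=1$ and $L_j=Q$. For one on the right put $\varsigma_j=-1$ and $L_j=1-Q$. Let $D_j=D_j(Q)$ be the area of its chamber. The slow variables are $h=(Q,W,E_1,\dots,E_n)$, and $h_\eps(t)$ denotes their actual motion. The flow preserves Lebesgue measure $\mu$ in the coordinates $(Q,W,q_j,v_j)$.

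\subsection{The averaged equation}

In the slow time $\eps t$, the averaged vector field $\bar H$ is given by
\[
\dot Q=W,\qquad \dot W=\sum_j\varsigma_j\frac{\ell E_j}{D_j},\qquad \dot E_j=-\varsigma_jW\frac{\ell E_j}{D_j}.
\]
Let $\bar h$ be the solution with $\bar h(0)=h_\eps(0)$. It conserves the energy $\mathcal E=W^2/2+\sum E_j$ and the adiabatic invariants $J_j=E_jD_j$. Hence $Q$ oscillates in the strictly convex potential $\sum J_j/D_j(Q)$. Let $1/\omega(\mathcal E,J)$ be the period, and let $\phi\in\mathbb R/\mathbb Z$ be the fraction of a period elapsed since the left turning point. Away from equilibria, $(\mathcal E,J,\phi)$ are smooth coordinates.

Fix a compact set $\mathcal K\subset\mathbb R^{n+2}$ of positive measure such that every averaged solution starting in $\mathcal K$ is nonconstant and stays in $\{0<Q<1,\ E_j>0\}$. The initial condition is distributed according to the normalized restriction $P$ of $\mu$ to $\{h\in\mathcal K\}$.

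\subsection{The main results}

\begin{thm}\label{t:size}
Let $N=N(M)\ge M^{1/2}$, and put
\[
\delta_M=\sup_{0\le t\le N}|h_\eps(t)-\bar h(\eps t)|,\qquad
\rho_M=\min\Bigl\{1,\frac{N^{3/2}\sqrt{\log M}}{M}\Bigr\}.
\]
Then
\[
\lim_{C\to\infty}\ \liminf_{M\to\infty}\ P\bigl(C^{-1}\rho_M\le\delta_M\le C\rho_M\bigr)=1.
\]
In particular, $\delta_M\to0$ in probability if and only if $N=o\bigl(M^{2/3}(\log M)^{-1/3}\bigr)$.
\end{thm}

This follows from two limit theorems. Define
\[
G_j=\varsigma_j\Bigl(W\frac{\partial}{\partial E_j}-\frac{\partial}{\partial W}\Bigr),\qquad
\sigma_j^2(h)=\frac{L_j^2}{2\pi}\Bigl(\frac{\ell s_j}{D_j}\Bigr)^3 .
\]
Let $\mathcal B_1,\dots,\mathcal B_n$ be standard Brownian motions, independent of each other and of $h_\eps(0)$. Convergence of processes means convergence in distribution in the Skorokhod space, jointly with $h_\eps(0)$.

\begin{thm}\label{t:clt}
For each $T>0$, the process
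\[
\frac{h_\eps(u/\eps)-\bar h(u)}{\sqrt{\eps\log(1/\eps)}},\qquad 0\le u\le T,
\]
converges to the solution of
\[
dY=D\bar H(\bar h)\,Y\,du+\sum_j\sigma_j(\bar h)\,G_j(\bar h)\,d\mathcal B_j,\qquad Y(0)=0.
\]
\end{thm}

\begin{thm}\label{t:long}
Suppose that $N/M^{1/2}\to\infty$ and $N\le M^\gamma$ for some fixed $\gamma<3/4$. Let $\Sigma_j^2>0$ be the time average of $(WD_j\sigma_j)^2$ over the orbit $\bar h$. Evaluate $J$ and $\phi$ along the actual motion, lifting $\phi$ to $\mathbb R$, and evaluate $\omega$ and its derivatives at $h_\eps(0)$. Then, jointly and for $0\le u\le1$,
\[
\frac{J_j(uN)-J_j(0)}{\eps\sqrt{N\log N}}\Longrightarrow\Sigma_j\mathcal B_j(u),\qquad
\frac{\phi(uN)-\phi(0)-\eps uN\omega}{\eps^2N^{3/2}\sqrt{\log N}}\Longrightarrow
\sum_j\frac{\partial\omega}{\partial J_j}\Sigma_j\int_0^u\mathcal B_j(u')\,du' .
\]
The vector $\partial\omega/\partial J$ never vanishes.
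\end{thm}

\begin{rem}
The limits depend on the scatterers only through their total area in each cap.
\end{rem}

\begin{rem}
Our assumption on the container is stronger than Wright's. The proof does not cover the stadium or three dimensions. The bound $\gamma<3/4$ comes from the method. It exceeds the exponent $2/3$ at which the averaged motion fails, but we prove nothing about the later approach to thermal equilibrium.
\end{rem}

\section{Preparatory material}\label{s:prep}

Choose small compact neighborhoods $\cV\subset\cV_1\subset\cV_2\subset\cV_3$ of the union of the averaged orbits that start in $\mathcal K$, each in the interior of the next. From now on $c/\eps\le N\le M^\gamma$ with $\gamma<3/4$, and $\eps$ is small. The letters $c,C$ denote positive constants independent of $\eps$ and $N$. We write $X\lesssim Y$ for $X\le C|\log\eps|^CY$. Set
\begin{gather*}
a_N=\sqrt{N\log N},\qquad K=2\lceil\log^2\eps\rceil,\qquad \Lambda=\lceil\eps^{-3/4}\rceil,\\
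A=\lceil\exp((\log N)^{1/3})\rceil,\qquad B=\lceil N^{1/2}(\log N)^{1/4}\rceil .
\end{gather*}
The number $A$ exceeds every power of $K$ and is smaller than every positive power of $1/\eps$. Also $B\le\eps^c\Lambda$ and $N/\Lambda\le\eps^c\sqrt N$.

\subsection{Billiard maps with the piston held fixed}

We follow each particle in the unfolded picture, so reflections at the fixed flat walls do not count as collisions. A \emph{flight} is the motion between consecutive collisions with scatterers. Its straight pieces are its \emph{legs}. We omit the index $j$ when only one particle is involved.

By the Main Assumption, scatterers touch both edges of the strip, and no leg crosses the strip. Moreover, \emph{free segments in the open strip have length at most some $R_0$}. Otherwise translates of them would converge to a free vertical line, which must be an edge. But a long segment just inside an edge cuts the scatterers that touch that edge.

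Hold the piston at $Q$ and unfold at it as well. This gives a Sinai billiard on a torus, whose only corridor is vertical and has width $2L$. Its collision space $\Omega=\{x=(r,\varphi)\}$ and its invariant probability measure $d\nu=\mathrm{const}\cdot\cos\varphi\,dr\,d\varphi$ do not depend on $Q$. In terms of the direction and the offset of the outgoing line, $\nu$ is a multiple of Lebesgue measure. All functions on $\Omega$ that we average are invariant under the unfolding symmetries.

Let $F=F_Q$ be the collision map and $\tau$ the free path length. Say that $x$ \emph{exits} if its outgoing ray leaves the strip without a collision. In that case put $p(x)=|v^\perp|/|v|$ and $m(x)=1/p(x)$. Otherwise put $p(x)=0$ and $m(x)=1$. An exiting ray starts within $R_0/m$ of an edge, hence within $Cm^{-1/2}$ of a point where a scatterer touches the edge. Therefore
\begin{equation}\label{e:geom}
\tau=2Lm+\cO(1),\qquad \cos\varphi\le Cm^{-1/2}\ \text{ at both ends of the flight.}
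\end{equation}

Let $\Gamma$ be the length of the curved boundary of the chamber. Exits correspond to collisions with the piston, so Santal\'o's formula and the cosine law give
\begin{equation}\label{e:means}
\nu(\tau)=\frac{\pi D}{\Gamma},\qquad \nu(p)=\frac{\pi\ell}{4\Gamma},\qquad
\nu\{m>u\}=\frac\ell\Gamma\bigl(1-\sqrt{1-u^{-2}}\bigr)\quad(u\ge1).
\end{equation}
We separate the long flights by means of
\[
z=(m\wedge B-A)_+,\qquad y=\bigl(\tau-2L(m-A)_+,\ p\bigr),\qquad z^\sharp=(m\wedge B-A+1)_++\nu(z).
\]
Write $\bar y(Q)=\nu(y)$. Then $|y|\le C_0A$ for some $C_0$, and
\begin{equation}\label{e:mom}
\begin{gathered}
\nu(z)\asymp 1/A,\qquad \operatorname{Var}_\nu z\sim\frac{\ell}{2\Gamma}\log N,\qquad \nu(|y|^2)\le C\log A,\\
\bar y+(2L\nu(z),0)=(\nu(\tau),\nu(p))+\cO(1/B).
\end{gathered}
\end{equation}

We also need to measure how nearly a leg is tangent to a scatterer. Consider the scatterers within distance $R_0$ of a scatterer at an end of the leg, other than those at its ends. For each of them, take the absolute value of the minimum, over the leg, of the signed distance to its boundary. The \emph{clearance} of the leg is the least of these numbers and of a constant $c_1$. We take $c_1$ much smaller than the distances between scatterers and from scatterers to the piston.

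Let $x_0,\dots,x_K$ be consecutive scatterer collisions of one particle. For $l<K$, let $\mathsf g_l$ be the least clearance of the legs from $x_l$ to $x_{l+1}$. Let $\mathsf g_K$ be the clearance of the whole outgoing ray of $x_K$, regarded as a leg with one end. Put
\begin{equation}\label{e:defs}
m_l=m(x_l),\qquad d_l=\min\{\cos\varphi(x_l),\sqrt{m_l}\,\mathsf g_l\},\qquad
\Delta=\sum_{l<K}m_l,\qquad \mm=m_K\wedge\Lambda .
\end{equation}
The next two lemmas hold uniformly for the values of $Q$ that occur in $\cV_3$.

\begin{lem}\label{l:pair}
Let $x_l=F^lx_0$. For $u\ge1$ and $0\le l\le K$,
\[
\int_{\Delta\ge u}\mm\,d\nu\lesssim u^{-3/2},\qquad
\int_{\Delta\le\eps^{-1/2}}\mm\min\Bigl\{1,\frac{K\eps\Delta}{d_l}\Bigr\}d\nu\lesssim\frac1\Lambda,\qquad
\int z^\sharp(x_K)\,\Delta\,d\nu=o(1).
\]
\end{lem}

\begin{proof}
We use unstable curves and homogeneity strips as in~\cite[Ch.~5]{CM}, and the following form of the growth lemma~\cite[Lemma~3.2]{DZ1}. Cut the image under $F^l$ of a homogeneous unstable curve into its homogeneous pieces. Then the suprema on these pieces of the Jacobian of $F^{-l}$ have sum at most $C$. The constant is uniform by~\cite[Theorem~2.5]{DZ2}.

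The initial curve need not be homogeneous. Indeed, it meets boundedly many smoothness domains with $\tau\in[k,k+1]$, and there the expansion is comparable to $(k+1)/\cos\varphi(Fx)$. The $i$th homogeneity strip has $\cos\varphi\asymp i^{-2}$. By \eqref{e:geom}, the sum for the first iterate is at most $C\sum_{k\ge1}\sum_{i\ge ck^{1/4}}k^{-1}i^{-2}<\infty$.

Say that $S\subset\Omega$ has \emph{width} at most $b$ if it meets each unstable curve in a set of length at most $b$. Then $F^{-l}S$ has width at most $Cb$. On $F\{m\ge u\}$ we have $\cos\varphi\le Cu^{-1/2}$, and the incoming direction lies in a set of measure $\cO(1/u)$. Fixing that direction gives boundedly many unstable curves. Hence
\begin{equation}\label{e:width}
\nu\{m_i\ge u,\ x_l\in S\}\le Cu^{-3/2}b\qquad(l>i).
\end{equation}

The rays issuing from an unstable curve diverge, and their direction is a parameter comparable to arc length. So $\{m\ge k\}$ has width $\cO(1/k)$, and $\{\cos\varphi\le\delta\}$ has width $\cO(\delta)$. The rays within $\delta$ of tangency to a given scatterer at distance about $k$ occupy length $\cO(\delta/k)$. A flight ends in the same strip or an adjacent one, so boundedly many scatterers matter for each integer $k$. Summing over $k\le1/\delta$, and discarding the longer flights, shows that the set where a clearance is at most $\delta$ has width $\cO(\delta\log(2/\delta))$.

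Now \eqref{e:width} and its time reversal give, for $i\ne l$ and $\delta\le1$,
\begin{equation}\label{e:pair}
\nu\{m_i\ge u,\ m_l\ge k\}\le Cu^{-3/2}k^{-1},\qquad
\nu\{m_i\ge u,\ d_l\le\delta\}\le Cu^{-3/2}\delta\log(2/\delta).
\end{equation}
The second bound also holds for $i=l$. If $m_l\asymp k$ and $d_l\le\delta$ with $\delta$ small, then one of the legs has its direction in a set of measure $\cO(1/k)$. For each direction its offset lies in a set of measure $\cO(\delta k^{-1/2})$. Sum over dyadic $k\ge u$.

If $\Delta\ge u$, then $m_i\ge u/K$ for some $i<K$. Integrating the first bound of \eqref{e:pair} over $k\le\Lambda$ proves the first claim. For the second, split dyadically into the sets where $\mm\asymp k$ and $\Delta\asymp u$. By the second bound of \eqref{e:pair}, each contributes
\[
\lesssim k\,\eps u\max(k,u)^{-3/2}\le\eps u^{1/2}\le C\eps^{3/4}.
\]
Finally, by symmetry the first bound of \eqref{e:pair} implies the bound $C(uk)^{-5/4}$. Integrating it shows that the third integral is $\cO(KA^{-1/4})$.
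\end{proof}

\begin{lem}\label{l:mix}
For $g$ equal to $z$, $z^2$, $m\wedge\Lambda$ or a component of $y$, put $\|g\|=1+\sup|g|$. For a Lipschitz function $g$, let $\|g\|$ be its Lipschitz norm. There is $c>0$ such that, for any two such functions,
\[
|\nu(g_1\cdot g_2\circ F^l)-\nu(g_1)\nu(g_2)|\le Ce^{-cl}\|g_1\|\,\|g_2\|.
\]
Consequently $\nu\bigl(|\sum_{l<K/2}(y\circ F^l-\bar y)|^2\bigr)\le CK\log^2A$.
\end{lem}

\begin{proof}
For Lipschitz functions we use~\cite[Theorems~2.1--2.3 and~2.5]{DZ2}, which allow infinite horizon. They concern dispersing billiard maps on a common collision space, with uniform bounds on the curvatures, the $C^3$ norms and the minimal free path. The transfer operators of such maps have spectral gaps on a common Banach space, and the resulting correlation bounds are locally uniform with respect to a distance $d_{\cF}$. Two maps are close in $d_{\cF}$ when their inverses, with their derivatives and Jacobians, are close outside a small neighborhood of the singularities. As $Q'\to Q$, we have $F_{Q'}^{-1}\to F_Q^{-1}$ in $C^1$ on compact sets that avoid the singularities. So $Q\mapsto F_Q$ is continuous, and compactness gives uniform constants, as in~\cite[Theorem~2.11]{DZ2}.

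Now let $g$ be one of the listed functions. Remove the points whose flight is longer than $1/\delta$, or has a clearance or a collision cosine below $\delta$. They have measure $\cO(\delta^{1/2})$. On the ball of radius $\delta^C$ about any remaining point, the flight keeps its endpoint scatterers and $g$ is $\delta^{-C}$-Lipschitz. So off the removed set, $g$ agrees with a function bounded by $\|g\|$ and of Lipschitz norm at most $\delta^{-C}\|g\|$. Take $\delta=e^{-c'l}$ with $c'$ small.

For the last claim, bound the $l$th covariance by $C\min\{\log A,A^2e^{-cl}\}$ and sum.
\end{proof}

\subsection{Analysis of collisions}

Now let the piston move, with $h\in\cV_3$. In the coordinates $(X,q_j)$, where $X=Q/\eps$, the kinetic energy is Euclidean. A collision of particle $j$ with the piston is the orthogonal reflection in the hyperplane $q_j^\perp=\eps X$. It changes $h$ by $-2\eps|v_j^\perp|G_j+\cO(\eps^2)$, where $v_j$ is the incoming velocity.

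By conservation of momentum and energy, the jump of $h$ is also at most $C\eps$ times the jump of $v_j^\perp$. During one visit of the particle to the tube, $v_j^\perp$ changes monotonically. Piston collisions in different visits are a time at least $c$ apart. Hence, on every orbit and while $h\in\cV_3$,
\begin{equation}\label{e:slow}
|h_\eps(t_1)-h_\eps(t_2)|\le C\eps(1+|t_1-t_2|).
\end{equation}

An exiting flight with $m\le3\Lambda$ has $|v^\perp|\gg\eps$, so it meets the piston exactly once. Its two legs have comparable slopes, and durations comparable to $m$. The cosine bound in \eqref{e:geom} still holds. With $s$ and $L$ evaluated at its start, its duration $T$ satisfies
\begin{equation}\label{e:dur}
sT=2Lm+\cO(1+\eps m^2).
\end{equation}

Define the momentum deficit of particle $j$ by
\[
Z_j(t)=\int_0^t\frac{\ell E_j}{D_j}\,dt'-\sum 2|v_j^\perp|,
\]
the sum being over its piston collisions up to time $t$. Suppose that all flights up to time $t$ have $m\le3\Lambda$, and that $|v_j|/|v_j^\perp|\le3\Lambda$ initially. For smooth $g$, Taylor's formula gives
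\begin{equation}\label{e:ito}
g(h_\eps(t))-g(h_\eps(0))=\eps\int_0^t\bar Hg\,dt'+\eps\sum_j\int_0^tG_jg\,dZ_j+\cO(\eps^2(1+t)).
\end{equation}

We shall often use the \emph{flux formula}. Since $\mu$ is invariant, the scatterer collisions of one particle, integrated over all orbits, have intensity
\begin{equation}\label{e:flux}
2\Gamma s^2\,dt\,ds\,d\nu(x)\,d\mu',
\end{equation}
where $\mu'$ is Lebesgue measure for the piston and the other particles. For piston collisions the analogous intensity is proportional to the relative normal velocity. For both kinds, collisions with $h\in\cV_3$ and $m\ge u$ have intensity $\cO(u^{-2})$ when $u\le C\Lambda$. Here $m$ means $|v|/|v^\perp|$ at a piston collision.

\subsection{Conditional estimates given a coarse record of the past}

An \emph{event} is a collision with a scatterer or with the piston. Events are ordered by their times $t_f$. If $e$ is a scatterer event, then $e+l$ denotes the $l$th subsequent scatterer event of the same particle.

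For a scatterer event $f$, let $x_f$ be the outgoing state. Let $y_f^\circ=(sT-2L(m-A)_+,\,p)$, computed for the flight that ends at $f$ and with the first component clipped to $[-C_0A,C_0A]$. At a particle's first scatterer event put $y_f^\circ=0$. The \emph{record} of $f$ consists of the label of the particle and a random rounding of
\begin{equation}\label{e:record}
\bigl(t_f,\ h_\eps(t_f)/\eps,\ m(x_f)\wedge\Lambda,\ y_f^\circ\bigr).
\end{equation}
Each component $Y$ is rounded to $\lfloor Y+U\rfloor$, with $U$ uniform on $[0,1]$. This has mean $Y$. All the times share one $U$, so that recorded times are monotone. Otherwise the variables $U$ are independent, and they are indexed by particle, collision number and component. They are independent of the orbit.

At time $0$ we record, in the same way, the numbers $\hat m_j=\min\{\Lambda,|v_j|/|v_j^\perp|\}$. Let $\cF_e$ be generated by the initial values of $Q,W,q_j,s_j$ and by the ordered list of records up to $e$.

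A scatterer event is \emph{alive} if it and all earlier records show a time at most $N+1$, a value of $h$ in $\cV$, and values of $m$ and $\hat m_j$ at most $B$. There are $\cO(N)$ alive events. Write $h_f,y_f,z_f$ for the values computed from the record of $f$, and $Q_f$ for the first component of $h_f$. Since $A$ and $B$ are integers, $z_f$ is an unbiased rounding of $z(x_f)$. Also $|z_f-\nu(z)|\le z^\sharp_f:=z^\sharp(x_f)$. Put
\[
\Xi_e=\sum_{K/2<l\le K}\bigl(y_{e+l}-\bar y(Q_e)\bigr).
\]

\begin{prop}\label{p:cond}
With $e$ running over the alive events of any one particle,
\begin{itemize}
\item[(a)] $\EE\sum_e\bigl|\EE[z_{e+K}-\nu(z)\mid\cF_e]\bigr|=o(\sqrt N)$;
\item[(b)] $\EE\sum_e\bigl|\EE[(z_{e+K}-\nu(z))^2\mid\cF_e]-\frac{\ell}{2\Gamma}\log N\bigr|=o(N\log N)$;
\item[(c)] $\EE\sum_e\bigl|\EE[\Xi_e\mid\cF_e]\bigr|=o(\sqrt N)$ and $\EE\sum_e|\Xi_e|^2\le CNK\log^2A$;
\item[(d)] $\EE\sum_ez^\sharp_{e+K}\min\bigl\{a_N,\sum_{e<f<e+K}z_f^\sharp\bigr\}=o(N)$, where $f$ runs over the scatterer events of all the particles.
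\end{itemize}
\end{prop}

The proof occupies Section~\ref{s:shadow}.

\section{Proof of the main results}\label{s:proof}

\subsection{Main steps in the proof of convergence in distribution}

\begin{prop}\label{p:fclt}
Let $\Phi_1,\dots,\Phi_n$ be bounded Lipschitz functions of $h$ with values in $\mathbb R^k$. Suppose that $\eps N$ is constant or tends to infinity. Then, with probability tending to one, $h_\eps(t)\in\cV$ for all $t\le N$. The process
\[
a_N^{-1}\sum_j\int_0^{uN}\Phi_j(h_\eps)\,dZ_j,\qquad 0\le u\le1,
\]
converges to a continuous process. Given $h_\eps(0)$, the limit is centered Gaussian, with independent increments and covariance
\[
\lim\frac1N\int_0^{uN}\sum_j(\sigma_j^2\Phi_j\Phi_j^T)(\bar h(\eps t))\,dt.
\]
\end{prop}

\begin{proof}
Let $t_*$ be the time of the first scatterer event that is not alive. Put $t_*=0$ if the initial record already violates the conditions. By \eqref{e:flux}, the probability that the cause is a large $m$ or $\hat m_j$ is $\cO(N/B^2+1/B)=o(1)$.

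\paragraph*{Step 1: Reduction to sums over events.}
Fix a particle and a bounded Lipschitz function $\Phi$. Define
\[
S^z[\Phi](t)=\sum\Phi(h_e)\bigl(z_{e+K}-\nu(z)\bigr),\qquad S^y[\Phi](t)={\sum}'\,\Phi(h_e)\,\Xi_e .
\]
Both sums run over the alive events of the particle with recorded time at most $t$. In the second, the collision number of $e$ is restricted to one residue class modulo $K/2$, chosen in Step 2.

We first note that all \emph{runs} are uniformly $o(a_N)$ in probability. By a run we mean a sum $S$ of at most $K$ consecutive terms $z^\sharp_{e+K}$ of one particle, with $e$ alive. Each term is at most $B$. The terms that come after the partial sum has reached $S/2$ therefore contribute at least $(S/2-B)\min\{a_N,S/2\}$ to the sum in Proposition~\ref{p:cond}(d). Since $B=o(a_N)$, the assertion follows.

Next we claim that, in probability and uniformly in $t\le t_*$,
\begin{equation}\label{e:red}
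\sum\Phi(h)\Bigl[(sT,p)-\Bigl(\frac{\pi D}\Gamma,\frac{\pi\ell}{4\Gamma}\Bigr)\Bigr]
=S^y[\Phi](t)+\bigl(S^z[2L\Phi](t),0\bigr)+o(a_N).
\end{equation}
The sum on the left is over the flights completed by time $t$. We list the errors.
\begin{itemize}
\item Clipping, and evaluating the slow variables up to $K$ flights earlier, cost $\cO(\eps K\sum m^2)$ by \eqref{e:slow} and \eqref{e:dur}. This has expectation $\lesssim\eps N$.
\item The rounding errors of $y$ and $z$ form martingales with bounded increments. They contribute $\cO(\sqrt N)$ in probability.
\item The difference of the means in \eqref{e:mom} contributes $\cO(N/B)$.
\item At the end of the sums we lose $\cO(KA+B)$ and boundedly many runs.
\item At the beginning we lose $\cO(KN^{1/4})$. Indeed, by \eqref{e:flux} the initial flight and the next $K$ have $m\le N^{1/4}$, except with probability $\cO(KN^{-1/4})$.
\end{itemize}
All of these are $o(a_N)$, which proves \eqref{e:red}.

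Over one flight $Z$ increases by $\frac{\ell s}{2D}\,sT-2sp+\cO(\eps m^2)$. In this combination the centering terms of \eqref{e:red} cancel.

\paragraph*{Step 2: Control of the short flights.}
By Proposition~\ref{p:cond}(c), some residue class satisfies $\EE\sum'|\Xi_e|^2\le CN\log^2A=o(a_N^2)$. Split it into two classes modulo $K$. Since $\Xi_e$ is $\cF_{e+K}$-measurable, the sum over each class becomes a martingale when the conditional means are subtracted. Doob's inequality and (c) give $\sup_t|S^y[\Phi](t)|=o(a_N)$ in probability. Hence, uniformly in $t\le t_*$,
\begin{equation}\label{e:red2}
\int_0^t\Phi(h_\eps)\,dZ=S^z[\ell sL\Phi/D](t)+o(a_N)\quad\text{in probability.}
\end{equation}

\paragraph*{Step 3: The characteristic function of the long flights.}
Now let $e$ run over the scatterer events of all the particles. Let the $g_e$ be real, uniformly bounded, $\cF_e$-measurable, and zero unless $e$ is alive. For $f=e+K$ put
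\[
\zeta_f=\frac{g_e(z_f-\nu(z))}{a_N},\qquad V_f=\frac{\ell g_e^2}{2\Gamma N}.
\]
We claim that, for every bounded function $Y_0$ of $h_\eps(0)$ and uniformly in the $g_e$,
\begin{equation}\label{e:char}
\EE\Bigl[Y_0\exp\Bigl(i\sum\zeta_f+\tfrac12\sum V_f\Bigr)\Bigr]=\EE Y_0+o(1).
\end{equation}

Telescope the product in chronological order. The term for $f$ is $Y_{<f}(e^{i\zeta_f+V_f/2}-1)$, where $Y_{<f}$ is $Y_0$ times the earlier factors. These partial products are bounded, because $\sum V_f\le C$. Also $|\zeta_f|+V_f\le Cz_f^\sharp/a_N$. By (d), replacing each $Y_{<f}$ by the $\cF_e$-measurable product $Y_{\le e}$ costs $o(1)$ in all. Now expand
\[
e^{i\zeta_f+V_f/2}-1=i\zeta_f-\tfrac12(\zeta_f^2-V_f)+\cO\bigl((B/a_N)(\zeta_f^2+V_f)\bigr)
\]
and condition on $\cF_e$. Parts (a) and (b) give \eqref{e:char}.

\paragraph*{Step 4: Tightness.}
In $a_N^{-1}S^z[\Phi](uN)$, let each term enter at the recorded time of $e+K$ rather than that of $e$. This changes the process by at most a constant times a run divided by $a_N$. The new process is adapted to the records with recorded time at most $uN$.

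Let $u_0$ be a stopping time for this filtration. The event that the recorded time of $e$ lies in $(u_0N,(u_0+\delta)N]$ belongs to $\cF_e$. We may therefore include its indicator in $g_e$, and then $\sum V_f\le C\delta+o(1)$. By \eqref{e:char} and the bound on runs, the increment over $(u_0,u_0+\delta]$ tends to zero in probability whenever $\eps,\delta\to0$. In the same way \eqref{e:char} gives tightness at fixed times. These are the hypotheses of Aldous's tightness criterion~\cite{Al}. The jumps are $\cO(B/a_N)$, so all limits are continuous.

\paragraph*{Step 5: Identification of the limit.}
By \eqref{e:ito}, \eqref{e:red2} and tightness, $J$ changes by $\cO(\eps a_N)=o(1)$ in probability before $t_*$. The energy $\mathcal E$ is constant. So $h_\eps$ stays near the initial periodic orbit, and $t_*>N$ with probability tending to one.

The first component of \eqref{e:red} now gives, for each particle and in probability,
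\[
\sum_{t_e\le uN}\Phi(h_e)=\int_0^{uN}\Phi\,\frac{\Gamma s}{\pi D}\,dt+o(N).
\]
Let $\vartheta$ be a step function on $[0,1]$ with values in $\mathbb R^k$. For an alive event of particle $j$ take $g_e=(\ell s_jL_j/D_j)\,\vartheta\cdot\Phi_j$, with $h$ and the time read from the record. Since
\[
\Bigl(\frac{\ell sL}D\Bigr)^2\frac{\ell}{2\Gamma}\,\frac{\Gamma s}{\pi D}=\sigma^2,
\]
we obtain, in probability,
\[
\sum V_f=\frac1N\int_0^N\sum_j\sigma_j^2(h_\eps)\,\bigl(\vartheta(t/N)\cdot\Phi_j(h_\eps)\bigr)^2dt+o(1).
\]

Fix $T$. By \eqref{e:ito} and Gronwall's inequality, on every interval of length $T/\eps$ the path $h_\eps$ is uniformly close to a solution of the averaged equation. That solution lies near the initial periodic orbit. If $\eps N$ is constant, this lets us replace $h_\eps(t)$ by $\bar h(\eps t)$ in the integral. If $\eps N\to\infty$, letting $T\to\infty$ shows that with either path the integrand may be replaced by its average over that orbit.

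So $\sum V_f$ converges in probability to a function of $h_\eps(0)$. Then \eqref{e:char} identifies the finite-dimensional distributions of the limit.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{t:clt}]
Take $N=T/\eps$, and apply \eqref{e:ito} to the coordinates of $h$. By Proposition~\ref{p:fclt} with $\Phi_j=G_j$, the terms containing $dZ_j$, divided by $\sqrt{\eps\log(1/\eps)}$, converge to $\sum_j\int\sigma_jG_j\,d\mathcal B_j$. Gronwall's inequality shows that the normalized deviation is bounded in probability. We may therefore linearize $\bar H$ along $\bar h$, with an error that tends to zero. The solution of a linear integral equation depends continuously on its forcing term, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:long}]
We have $\bar HJ_j=0$, $G_jJ_j=\varsigma_jWD_j$, and $G_iJ_j=0$ for $i\ne j$. Since $\eps^2N=o(\eps a_N)$, the first limit follows from \eqref{e:ito} and Proposition~\ref{p:fclt}. The functions $G_j\phi$ are single valued, so in the same way
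\[
\phi(t)-\phi(0)=\eps\int_0^t\omega(\mathcal E,J(t'))\,dt'+\cO(\eps a_N)
\]
in probability. Expand $\omega$ to first order and divide by $\eps^2Na_N$. The errors are $\cO(1/(\eps N)+\eps a_N)=o(1)$, which gives the second limit.

It remains to prove that $\partial\omega/\partial J\ne0$. Let $\alpha$ be the area of the left chamber, $\alpha_0$ the total area, and $I_1,I_2$ the sums of the $J_j$ on the two sides. Then
\[
\frac{W^2}2=\mathcal E-\frac{I_1}{\alpha}-\frac{I_2}{\alpha_0-\alpha}
=\mathcal E\,\frac{(\alpha-\alpha_-)(\alpha_+-\alpha)}{\alpha(\alpha_0-\alpha)}.
\]
For fixed $\mathcal E$, the turning points $\alpha_\pm=\bar\alpha\pm r$ are smooth coordinates equivalent to $(I_1,I_2)$. The period is
\[
\frac1\omega=\frac{\sqrt2}{\ell\sqrt{\mathcal E}}\int_0^\pi g(\bar\alpha+r\cos\theta)\,d\theta,\qquad g(\alpha)=\sqrt{\alpha(\alpha_0-\alpha)}.
\]
As $g$ is strictly concave, the derivative with respect to $r$ is negative for $r>0$.
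\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:size}]
It suffices to argue along subsequences on which $\eps N$ and $N^{3/2}\sqrt{\log M}/M$ have limits in $[0,\infty]$. Note that $\delta_M$ increases with $N$ and is bounded.

If $\eps N$ is bounded, use Theorem~\ref{t:clt}. Its limit is almost surely nonzero on $[0,1]$, since $\sigma_j>0$.

Suppose next that $\eps N\to\infty$ and that the second limit is finite. Then Theorem~\ref{t:long} applies. The distance $|h_\eps-\bar h|$ is comparable to the change in $J$ plus the distance of the phase error from $\mathbb Z$. The former is $o(\rho_M)$. The phase error divided by $\rho_M$ converges to a nonzero multiple of integrated Brownian motion. This gives both bounds.

If the second limit is infinite, apply the previous case at time $M^{2/3}(\log M)^{-1/3}$.
\end{proof}

\section{A shadowing estimate for the piston system}\label{s:shadow}

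We now prove Proposition~\ref{p:cond}. After an event $e$, we compare the true orbit with one in which the particle of $e$ sees a fixed piston. A tiny change of the initial directions turns one kind of orbit into the other. This change preserves the records up to $e$, and it nearly preserves $\mu$.

\subsection{An interpolating family of orbits}

Fix a particle, called \emph{tagged}, and one of its scatterer events $e$. Let $\chi\in\mathbb R^3$ be an independent random vector. We take its density to be smooth, compactly supported, and invariant under rotations of $(\chi_2,\chi_3)$. For $0\le\lambda\le1$, the \emph{$\lambda$-orbit} follows the true dynamics up to $t_e$. After that, two changes are made.
\begin{itemize}
\item The tagged particle is reflected in the hyperplane $q^\perp=(1-\lambda)Q_e+\lambda\eps X$ instead of $q^\perp=\eps X$.
\item Just after $e$, its position and velocity are moved by a rigid motion of the plane. This is the rotation by $(1-\lambda)\eps^{10}\chi_1$ about the origin, followed by the translation by $(1-\lambda)\eps^{10}(\chi_2,\chi_3)$. We omit this motion if $\cos\varphi(x_e)<\eps^2$.
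\end{itemize}
The moved particle ignores the scatterer that it is leaving. Let $x_0$ be the state in which its new line leaves that scatterer, and let $x_l=x_{e+l}$ for $l\ge1$. We use the notation \eqref{e:defs}, and we stop the orbit just after the time $t'=t_{e+K}$. When necessary, a superscript indicates the value of $\lambda$.

The $1$-orbit is the true orbit. In the $0$-orbit we have $x_l=F_{Q_e}^lx_0$, while the piston and the untagged particles evolve on their own and preserve $\mu'$.

The rigid motion adds a smooth independent noise to the direction and offset of the outgoing line. If $x_e$ has law $\nu$, the law of $x_0$ is therefore at most $2\nu$. Given $x_e$ with $\cos\varphi(x_e)\ge\eps^2$, the density of $x_0$ in the $0$-orbit has Lipschitz norm at most $\eps^{-C}$. So for the functions $g$ listed in Lemma~\ref{l:mix},
\begin{equation}\label{e:noise}
\EE_\chi\,g(F_{Q_e}^lx_0)=\nu(g)+\cO(\eps^{10})\qquad(l\ge K/2).
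\end{equation}
Events with $\cos\varphi(x_e)<\eps^2$ have intensity $\cO(\eps^4)$. They are negligible in every use of \eqref{e:noise} below.

For $r=1,2,3$, call an orbit \emph{$r$-regular} if three conditions hold: $h$ stays in $\cV_r$; initially $|v_j|/|v_j^\perp|\le r\Lambda$ for all $j$; and $m\le r\Lambda$ at all scatterer events before $t'$. On such an orbit, flights last at most $C\Lambda$, and the events of any one particle are a time at least $c$ apart.

\subsection{The linearized dynamics}

Consider a $3$-regular $\lambda$-orbit with $\Delta\le\eps^{-1/2}$, or an initial piece of one. Let $\xi_j,\eta_j$ be the components of $\delta q_j,\delta v_j$ normal to $v_j$, the normal vector being carried along by the reflections. Let $a\in\mathbb R^{n+1}$ consist of $\delta X$ and the components of the $\delta q_j$ along $v_j$. Define $b$ in the same way from $\delta W$ and the $\delta v_j$. Put $u=(\xi,a,\eta,b)$.

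Between events, $\eta$ and $b$ are constant, $\dot\xi=\eta$ and $\dot a=b$. At a scatterer event of particle $j$ the only change is
\[
\eta_j^+=\eta_j^-+R\,\xi_j,\qquad R=\frac{2\kappa s_j}{\cos\varphi}\ge c,
\]
where $\kappa$ is the curvature. At a piston event of particle $j$, both $(\xi_j,a)$ and $(\eta_j,b)$ are multiplied by one orthogonal matrix $\mathsf O$. This matrix is a smooth function of $v_j$, $W$ and the tilt, $\eps$ or $\lambda\eps$, of the hyperplane. It equals the identity at zero tilt. Hence $\mathsf O-I$ and its derivatives in $v_j,W,\lambda$ are $\cO(\eps)$.

We impose the boundary conditions
\begin{equation}\label{e:bc}
\xi=a=b=0\ \text{ at time }0,\qquad \eta=0\ \text{ at the final time.}
\end{equation}
A \emph{source} $(\alpha,\beta)$ is a prescribed additional jump, by $\alpha$ in $(\xi,a)$ and by $\beta$ in $(\eta,b)$. The \emph{uncoupled} problem is the one with every $\mathsf O$ replaced by $I$.

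\begin{lem}\label{l:scalar}
In the uncoupled problem, put a single source $(\alpha,\beta)$ in the components $(\xi_j,\eta_j)$, during flight number $l_0$ of particle $j$. Let $T_l$ be the duration of its $l$th flight, counting the incomplete first and last ones. Put $\mathcal I=|\alpha|/T_{l_0}+|\beta|$, replacing $T_{l_0}$ by $1$ if $l_0$ is the last flight. Then there is a unique solution, and on flight $l$
\[
|\eta_j|\le Ce^{-c|l-l_0|}\mathcal I,\qquad
|\xi_j|\le\begin{cases}Ce^{-c|l-l_0|}\mathcal I,&l\ne l_0,\\ |\alpha|+(T_{l_0}+C)|\beta|,&l=l_0.\end{cases}
\]
For $l<l_0$ we also have $|\eta_j|\le\mathcal I\prod_{l\le i<l_0}(1+cT_i)^{-1}$.
\end{lem}

\begin{proof}
Before the source, $\xi_j$ and $\eta_j$ have the same sign and nondecreasing moduli. At the end of flight $i$, the number $|\eta_j|$ is multiplied by at least $1+cT_i$. After the source the same holds with time reversed. So at the source $\xi^-=k_-\eta^-$ and $\xi^+=-k_+\eta^+$. Here $k_\pm\ge0$, $k_-\le T_{l_0}+C$ and $k_-+k_+\ge T_{l_0}$, with $k_+=\infty$ on the last flight. The jump conditions give
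\[
\eta^-=-\frac{\alpha+k_+\beta}{k_-+k_+},\qquad \eta^+=\frac{k_-\beta-\alpha}{k_-+k_+}.
\]
Thus $|\eta^\pm|\le\mathcal I$ and $|\xi^\pm|\le|\alpha|+k_-|\beta|$. The rest follows from the monotonicity and from the relation $R\xi=\eta^+-\eta^-$ at scatterer events.
\end{proof}

Let $w(t)=e^{c_0(t_0-t)/\Lambda}$, with $t_0$ arbitrary. Fix $c_0$ so small that the variation of $w$ over one flight uses at most half of the decay rate in Lemma~\ref{l:scalar}. Define
\[
\cN(u)=\sum_fw(t_f)\bigl(|\xi_j|+|a|+\Lambda|\eta_j|+\Lambda|b|\bigr)(t_f-),
\]
where $f$ runs over the piston events and $j$ is the particle of $f$.

\begin{lem}\label{l:lin}
For any finite set of sources, the coupled problem with conditions \eqref{e:bc} has a unique solution $u$. Write $u=u'+u''$, where $u'$ solves the uncoupled problem. Then at all times
\[
w\,(|u''|+\Lambda|b''|)\le C\eps\,\cN(u'),\qquad w\,|\eta''|\le C\eps\sup_t w|u|.
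\]
\end{lem}

\begin{proof}
Regard the jumps produced by $\mathsf O-I$ as additional sources $\mathbf j=(\alpha_f,\beta_f)$, with the norm $\|\mathbf j\|=\sum w(t_f)(|\alpha_f|+\Lambda|\beta_f|)$. Then $\|\mathbf j\|\le C\eps\,\cN(u)$, and $u''$ solves the uncoupled problem with sources $\mathbf j$.

Each flight contains at most one piston event. So Lemma~\ref{l:scalar} bounds the contribution of $(\xi'',\eta'')$ to $\cN(u'')$ by $C\Lambda\|\mathbf j\|$. The source at $f$ affects $a''$ and $b''$ only for $t>t_f$, by at most $|\alpha_f|+(t-t_f)|\beta_f|$ and $|\beta_f|$ respectively. The weight decays on the scale $\Lambda$, and there are $\cO(1)$ events per unit time. Hence $\cN(u'')\le C\Lambda\|\mathbf j\|$.

Since $\eps\Lambda\to0$, the linear equation for $\mathbf j$ is a contraction, and $\|\mathbf j\|\le C\eps\,\cN(u')$. The same description of $u''$ gives
\[
w(|u''|+\Lambda|b''|)\le C\|\mathbf j\|,\qquad w|\eta''|\le C\sup_fw(t_f)(|\alpha_f|+|\beta_f|),
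\]
and the two bounds follow.
\end{proof}

\subsection{Shadowing along good orbits}

Let $t_-$ be the time of the $K$th scatterer event of the tagged particle before $e$, or $-1$ if there is none. The displacement of the orbit will be controlled by the nondecreasing function
\[
\sU(t)=\begin{cases}K\eps^{3/2}e^{-c_0(t_e-t)/\Lambda},&t\le t_-,\\ K\eps,&t_-<t\le t_e,\\ K\eps\Delta,&t_e<t\le t'.\end{cases}
\]
We compare it with the distance of the orbit from singularities. Consider the line elements that lie along a tangent line to a scatterer, within $R_0$ of the point of tangency. Let $\mathsf c(q,v)$ be the distance from $(q,v/|v|)$ to this set, capped at $1$. We attach the following \emph{terms} to the orbit.
\begin{itemize}
\item[(T1)] For consecutive events $f<f'$, with time $0$ counted as an event, attach to time $t_{f'}$ the term
\[
(\mathsf a_f+\mathsf a_{f'})/\min\{1,t_{f'}-t_f\}.
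\]
Here $\mathsf a=m$ at the tagged piston events after $e$, $\mathsf a=m^2$ at the other piston events, and $\mathsf a=1$ otherwise.
\item[(T2)] For each scatterer event $f$, except the tagged ones after $e$, attach to time $t_f$ the term
\[
1/\mathsf c^-+1/\mathsf c^++m_f^2/r_f.
\]
Here $\mathsf c^\pm$ are evaluated just before and just after the collision, and $m_f$ is the larger value of $m\wedge\Lambda$ for the outgoing and the reversed incoming states. For $f\le e$, the number $r_f$ is the least distance to $\mathbb Z$ of the numbers $Y+U$ in the record of $f$. For $f>e$ put $r_f=1$.
\item[(T3)] To time $0$ attach $1/\mathsf c+\hat m_j^2/r_0$ for each particle, with $r_0$ defined from the initial record in the same way. To time $t'$ attach $\hat m_j/\mathsf c'$ for each untagged particle. Here $\hat m_j$ is evaluated at $t'$, and $\mathsf c'$ is the minimum of $\mathsf c$ and of the distances to the scatterers and the piston.
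\item[(T4)] To time $t'$ attach $\Delta+\sum_{l=0}^K1/d_l$.
\end{itemize}
Let $\err$ be the sum of all the terms, each multiplied by the value of $\sU$ at its time. Note that $\err\ge K\eps\Delta^2$.

\begin{lem}\label{l:shadow}
There is $c_*>0$ with the following property. Fix the variables $U$ and $\chi$, the collision number of $e$, and all initial data except the directions of the particles. Suppose that the $0$-orbit is $r$-regular with $r\le2$, and that $\err\le c_*$. Then a change of the initial directions produces an $(r+1)$-regular $1$-orbit such that:
\begin{itemize}
\item[(i)] the order of the events, the records up to $e$, and $m_K$ are unchanged;
\item[(ii)] $\err$ and $\Delta$ change by at most a factor $2$, and $t_e$ and $h(t_e)$ change by $\cO(\err)$;
\item[(iii)] the changes of the $y^\circ_{e+l}$, $1\le l\le K$, and of the $z_f^\sharp$, $e<f<e+K$, have total size $\cO(\err)$.
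\end{itemize}
The map between initial directions is injective and has Jacobian $1+\cO(\err)$. The same holds with the roles of $\lambda=0$ and $\lambda=1$ exchanged.
\end{lem}

\begin{proof}
Treat $Q_e$ as a fixed parameter. Let $\Pi_\lambda(\theta)$ be the vector of final directions of the $\lambda$-orbit with initial directions $\theta$. Near a nonsingular orbit it is a $C^2$ function of $(\lambda,\theta)$. By the uniqueness in Lemma~\ref{l:lin}, $D\Pi_\lambda$ is invertible. So the condition $\Pi_\lambda(\theta_\lambda)=\mathrm{const}$ is a differential equation for $\theta_\lambda$ with a $C^1$ right side. Write $\partial$ for the derivative along its solution. We estimate derivatives as long as the orbit is $3$-regular and $\err\le1$.

\paragraph*{Step 1: The size of the displacement.}
The derivative $u$ of the orbit solves the coupled problem with conditions \eqref{e:bc} and with the following sources. The rigid motion acts as the identity in our moving frames, and gives a source of size $\cO(\eps^{10})$. The tagged hyperplane turns at rate $\cO(\eps)$ about the set $\{q^\perp=Q_e,\ X=Q_e/\eps\}$. So the piston event in the flight from $x_l$ gives a source with
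\[
|\alpha|\le C\eps(m_0+\dots+m_l),\qquad |\beta|\le C\eps .
\]
Its normal part has $\mathcal I\le C\eps(1+\sum_{i<l}m_i)$.

Put $\mathsf s=K\eps\Delta\le(K\eps)^{1/2}$, and take $t_0=t_e$. The interval $[t_e,t']$ contains $\cO(\Delta)$ events, and $w\asymp1$ on it. By Lemma~\ref{l:scalar} and direct integration of $(a',b')$,
\[
w|u'|\le C\mathsf s,\qquad |b'|\le CK\eps,\qquad \cN(u')\le C\Lambda\mathsf s .
\]
Lemma~\ref{l:lin} then yields
\begin{equation}\label{e:u1}
w|u|\le C\mathsf s,\qquad w(|\eta''|+|b''|)\le C\eps\mathsf s .
\end{equation}

Only the tagged component of $\eta'$ is nonzero. By the product bound in Lemma~\ref{l:scalar}, each source contributes $\cO(\eps)$ to it just after $t_e$. Just after $t_-$, the quantity $w|\eta'|$ is $\cO(e^{-cK})$. With \eqref{e:u1}, this shows that $|\eta(t_1+)|\le C\sU(t_1)$ for $t_1=t_e$, and for $t_1=t_-$ when $t_->0$.

Restrict $u$ to the piece of orbit that ends just after $t_1$. It solves the problem with conditions \eqref{e:bc} and the single source $\beta=-\eta(t_1+)$ at the final time. Apply Lemma~\ref{l:lin} to this piece with $t_0=t_1$. Here $\cN(u')\le C\Lambda|\eta(t_1+)|$, so for $t\le t_1$
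\[
|\eta|+|a|+|b|/\eps\le Ce^{-c_0(t_1-t)/\Lambda}|\eta(t_1+)|.
\]
Altogether, on both sides of every event,
\begin{equation}\label{e:u2}
|\eta|+|a|+|b|\le C\sU(t)\quad(t\le t'),\qquad |b|\le C\eps\sU(t)\quad(t\le t_e).
\end{equation}

\paragraph*{Step 2: No singularity is crossed.}
At a scatterer event $R\xi_j=\eta_j^+-\eta_j^-$, so $|\xi_j|\le C\sU\cos\varphi$. The time, place and angle of the collision therefore have derivatives $\cO(\sU)$.

Integrating $\eta_j$ along a flight gives $|\xi_j|\le Cm\sU$ at a piston event, and $|\xi_j|\le C\hat m_j\sU$ at $t'$. At a piston event the relative normal velocity is at least $c/m$, so its time has derivative $\cO(m^2\sU)$. For the tagged piston events after $e$, \eqref{e:u1} improves this to $\cO(m\sU)$. Thus $|\partial t_f|\le C\mathsf a_f\sU$ for every event.

On any leg, the ratio $m=|v|/|v^\perp|$ satisfies $|\partial m|\le Cm^2|\eta_j|$. With \eqref{e:u2}, this shows that the vector \eqref{e:record} has derivative $\cO(m_f^2\sU)$ for $f\le e$. The same holds for the initial record, with $\hat m_j$ in place of $m_f$.

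Now consider the tagged flight from $x_l$, for $l<K$. Each leg lasts at least $cm_l$, and $|\xi|\le C\mathsf s$ on it. Hence $|\eta|\le C\mathsf s/m_l$, and so $|\partial m_l|+|\partial y^\circ_{e+l+1}|\le Cm_l\mathsf s$. By \eqref{e:geom}, $|\xi|\le C\mathsf s/\sqrt{m_l}$ at the scatterer end of each leg, and hence within any bounded distance of that end. Therefore $|\partial\mathsf g_l|\le C\mathsf s/\sqrt{m_l}$. This also holds for $l=K$, where $\eta=0$.

These estimates show that every factor in every summand of $\err$ has logarithmic derivative $\cO(\err)$. So $|\partial\err|\le C\err^2$. If $c_*$ is small, then $\err$, $\Delta$ and all the denominators stay within a factor $2$ of their initial values.

It follows that no two events exchange order, no collision becomes tangential, and no event enters through the final time. No new tangency appears either. It would lie within $R_0$ of an end of its leg that is in the strip. Such an end is a scatterer event or the position at time $0$ or $t'$, and these are controlled by (T2)--(T4). For the same reason, whether a state exits does not change. The numbers $r_f$ stay positive, so the records up to $e$ do not change. In particular $Q_e$ remains the recorded position. The final direction is fixed, so $m_K$ is constant.

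Except on the tagged flights after $e$, directions change by $\cO(K\eps)=o(1/\Lambda)$. Also $h$ changes by $o(1)$. So the orbit stays $(r+1)$-regular. The solution thus exists for all $0\le\lambda\le1$, and (i)--(iii) follow from the bounds above. Two initial points with the same image have the same $Q_e$, so injectivity follows from uniqueness for the differential equation.

\paragraph*{Step 3: The Jacobian.}
The Jacobian is $\det D\Pi_0/\det D\Pi_1$, so we must show that $|\partial\log|\det D\Pi_\lambda||\le C\err$. Let $\mathsf D$ be the matrix that takes the initial $\eta$ to the final $\eta$, when $\xi=a=b=0$ initially and there are no sources. It differs from $D\Pi_\lambda$ only by factors $s_j$, whose derivatives are $\cO(K\eps)$.

Suppose that a factor $I+\mathsf E$, with $\mathsf E$ infinitesimal, is inserted in the linearized flow at time $t_0$. Let $\mathsf T_1$ take the initial $\eta$ to $u(t_0-)$, and let $\mathsf T_2$ take $u(t_0+)$ to the final $\eta$. Then $\log|\det\mathsf D|$ changes by
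\[
\operatorname{tr}(\mathsf D^{-1}\mathsf T_2\mathsf E\mathsf T_1)=-\operatorname{tr}(\mathsf G\mathsf E),\qquad \mathsf G=-\mathsf T_1\mathsf D^{-1}\mathsf T_2 .
\]
The matrix $\mathsf G$ takes a source at $t_0$ to the value at $t_0-$ of the solution satisfying \eqref{e:bc}. We bound its entries by Lemmas~\ref{l:scalar} and~\ref{l:lin}, with $w$ centered at $t_0$.

\emph{Scatterer events.} A normal source has $\cN(u')\le C\Lambda\mathcal I$, and so $w|\eta|\le C\mathcal I$. For a unit source $\beta$ at the event itself, this also gives $R|\xi_j|\le C$ there. The variation of $R$ therefore contributes $\cO(|\partial R|/R)=\cO(\sU/\cos\varphi)$.

Moving the time of the event inserts the jump $(\partial t_f)\eta_j$ in $\xi_j$ just before it, and the jump $-(\partial t_f)\eta_j$ just after it. This contributes $\cO(\sU/\min\{1,T\})$, where $T$ is the duration of the preceding flight. Since $\mathsf c^\pm\le C\cos\varphi$, all these contributions sum to $\cO(\err)$.

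\emph{Piston events.} The action of $\mathsf O$ commutes with free motion, so the time of the event is irrelevant. The matrix $\mathsf E$ acts as $(\partial\mathsf O)\mathsf O^{-1}$ on positions and on velocities separately. So we need only the two diagonal blocks of $\mathsf G$.

A unit source $\alpha$ has $w|u'|\le C$ and $\cN(u')\le C\Lambda$, whence $w|u|\le C$. A unit source $\beta$ has $w(|\eta'|+|b'|)\le C$, $w|u'|\le C\Lambda$ and $\cN(u')\le C\Lambda^2$. The two bounds of Lemma~\ref{l:lin} then give $w|u|\le C\Lambda$ and $w(|\eta''|+|b''|)\le C\eps\Lambda$. So both blocks are bounded.

The contribution of the event is thus $\cO(\|\partial\mathsf O\|)$. This is $\cO(\eps\sU)$, plus $\cO(\eps)$ at each of the at most $K$ tagged piston events after $e$. The total is again $\cO(\err)$.
\end{proof}

\subsection{Estimates on the size of the bad sets}

Let $\hat\err^0=\min\{1,\err^0\}$ if the $0$-orbit is $1$-regular, and $\hat\err^0=1$ otherwise. Define $\hat\err^1$ in the same way for the true orbit, using $2$-regularity. Fix a Lipschitz function $\psi(h)\in[0,1]$ that equals $1$ near $\cV$ and is supported in the interior of $\cV_1$. Call $e$ \emph{admissible} if $\psi(h_\eps(t_e))>0$ and the orbit is $1$-regular up to $e$. Alive events are admissible. Integrals with respect to $\mu$ now include the expectation over $U$ and $\chi$.

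\begin{lem}\label{l:bad0}
For $\Lambda\le T\le\eps^{-2}$, with the sum taken over the admissible tagged events,
\[
\int\sum_{t_e\le T}\mm^0\,\hat\err^0\,d\mu\lesssim T/\Lambda .
\]
\end{lem}

\begin{proof}
We begin with a consequence of the flux formula. For $\delta\le1$, sum over the terms (T1) and (T2) of a true regular orbit in a time interval of length $T_1\ge1$. Then
\begin{equation}\label{e:tail}
\int\sum\min\{1,\delta\cdot\text{term}\}\,d\mu\le CT_1\,\delta\log(2/\delta)\,|\log\eps|.
\end{equation}
Indeed, $\mathsf a_f$ and $m_f^2$ have integral $\cO(\log\Lambda)$ against the flux. The conditions $\mathsf c^\pm<\delta$ and $r_f<\delta$ have relative measure $\cO(\delta)$, the latter independently of the orbit. If another event occurs within a small time $\delta$ of $f$, then at $t_f$ another particle is within $C\delta$ of a scatterer or of the piston. Given the state of the particle of $f$, this also has measure $\cO(\delta)$. For the gap after time $0$, integrate over $t_f$ instead. This proves \eqref{e:tail}. It holds equally for the untagged system and $\mu'$.

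\paragraph*{Step 1: Terms attached to times up to $t_e$.}
These terms and their weights do not depend on $\chi$. By \eqref{e:noise}, we may replace $\mm^0$ by a constant. A given term has weight $K\eps$ for at most $K+1$ choices of $e$. For each integer $k\ge0$, there are boundedly many other $e$ that follow it by a time in $[k,k+1]$. For these the weight is at most $K\eps^{3/2}e^{-c_0k/\Lambda}$. By \eqref{e:tail}, the terms (T1) and (T2) contribute
\[
\lesssim T(\eps+\Lambda\eps^{3/2})\lesssim T/\Lambda .
\]
For the terms at time $0$, the integral of $\min\{1,\delta\cdot\text{term}\}$ is $\cO(\Lambda\delta\log(2/\delta))$. They contribute $\lesssim\Lambda(\eps+\Lambda\eps^{3/2})\lesssim1$.

\paragraph*{Step 2: Terms that involve only the tagged particle.}
For the remaining terms we use \eqref{e:flux} at $e$. It suffices to obtain a bound $\lesssim1/\Lambda$ with respect to $ds\,d\nu(x_0)\,d\mu'$. Once the untagged state and $U$ are given, $Q_e$ is fixed, and Lemma~\ref{l:pair} applies to the integral over $x_0$.

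By that lemma, the set $\{\Delta>\eps^{-1/2}\}$ contributes $\lesssim\eps^{3/4}$, and so do the terms $1/d_l$. Split the rest into the sets $\{u\le\Delta<2u\}$, with dyadic $u\le\eps^{-1/2}$. On such a set $\int\mm^0d\nu\lesssim u^{-3/2}$, and $\sU\asymp\delta:=K\eps u$. The term $\Delta$ contributes $\lesssim\eps u^2\cdot u^{-3/2}\le\eps^{3/4}$. So do the terms (T1) for pairs of tagged events.

\paragraph*{Step 3: Terms that involve the other particles.}
Fix $u$ as above. The untagged orbit on $[t_e,t_e+Cu]$ does not depend on $x_0$ or $s$. It loses regularity on a set of $\mu'$-measure $\cO(u/\Lambda^2)$. By \eqref{e:tail}, the sum of $\min\{1,\delta\cdot\text{term}\}$ over its own terms (T1) and (T2) has $\mu'$-integral $\lesssim\delta u$. This includes the gap after $t_e$.

For the mixed terms we first integrate over the speed $s$, on which $\mm^0$ and $\Delta$ do not depend. A tagged event occurs at time $t_e+S/s$, where the path length $S\in[c,Cu]$ does not depend on $s$. This time has density $\cO(1/S)$, and $\cO(S)$ untagged events can come within unit time of it. So the mixed terms (T1) have $s$-integral
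\[
\lesssim\delta\Bigl(u+\sum\mathsf a_f\Bigr),
\]
where $f$ runs over the untagged events in $[t_e,t_e+Cu]$. The time $t'$ has $S\asymp u$, so each term (T3) has $s$-integral at most
\[
\frac Cu\int_{t_e}^{t_e+Cu}\min\{1,\delta\,\hat m_j/\mathsf c'\}\,dt .
\]
For each direction of particle $j$, the set $\{\mathsf c'<\delta'\}$ has measure $\cO(\delta')$. Also $\hat m_j$ has integral $\cO(\log\Lambda)$.

Both displayed bounds are independent of $x_0$. By the invariance of $\mu'$, their $\mu'$-integrals are $\lesssim\delta u$. Integrating over $x_0$ first gives the factor $u^{-3/2}$. The total is $\lesssim\eps u^{1/2}\le\eps^{3/4}$.
\end{proof}

For true orbits we have no analogue of Lemma~\ref{l:pair}. Instead we show that the good true orbits supplied by Lemma~\ref{l:shadow} already account for almost all of the flux.

\begin{lem}\label{l:bad1}
With the sum taken over the alive tagged events, $\ \EE\sum_e\mm^1\hat\err^1\lesssim N/\Lambda$.
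\end{lem}

\begin{proof}
Let $N_0=K\Lambda$. Let $\psi_1$ equal $1$ on $[0,2]$, vanish on $[3,\infty)$, and be linear in between. Put $\psi_f=\psi_1(t_f/N_0)\psi(h_\eps(t_f))$ and
\[
I_0=\int\sum_f\psi_f\,(m(x_f)\wedge\Lambda)\,d\mu,
\]
the sum being over all tagged scatterer events at positive times. Clearly $\int\sum_e\psi_{e+K}\mm^1d\mu\le I_0$. By \eqref{e:flux} and \eqref{e:noise}, $\int\sum_e\psi_e\mm^0d\mu=I_0+\cO(1)$.

By \eqref{e:slow}, the orbits that contribute stay in $\cV_1$ during $[0,3N_0]$. Those that are not $1$-regular there have measure $\cO(1/\Lambda+N_0/\Lambda^2)$. So inadmissible events contribute $\lesssim1$ to the last integral.

Apply Lemma~\ref{l:shadow} to the admissible events with $\hat\err^0\le c_*$. The value of $\psi_{e+K}$ on the new orbit differs from the old $\psi_e$ by $\cO(\err^0+\Delta/N_0)$. Change variables, and use Lemma~\ref{l:bad0} and the first bound of Lemma~\ref{l:pair}. This gives
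\[
I_0-\int\sum_e\psi_{e+K}\,\mm^1(1-\hat\err^1)\,d\mu\lesssim1 .
\]
Consequently
\begin{equation}\label{e:local}
\int\sum_e\psi_{e+K}\,\mm^1\hat\err^1\,d\mu\lesssim1 .
\end{equation}
By invariance, \eqref{e:local} also holds with the origin of time moved to any multiple $T_0$ of $N_0$.

Now let $e$ be alive. If $\Delta>\Lambda$, then some $m_l>\Lambda/K$, and the first such flight starts within time $C\Lambda$ of $t_e$. By \eqref{e:flux}, the expected number of these $e$ is $\lesssim N/\Lambda^2$. As $\mm^1\le\Lambda$, they contribute $\lesssim N/\Lambda$.

If $\Delta\le\Lambda$, choose $T_0$ with $N_0\le t'-T_0\le2N_0$, or $T_0=0$ if $t'\le N_0$. Relative to this origin, $\psi_{e+K}=1$. The orbit up to $e$ is regular because $e$ is alive. So if the orbit from $T_0$ to $t'$ is $2$-regular, so is the whole orbit.

When $T_0>0$, every summand of $\err^1$ also occurs in the version of $\err^1$ with origin $T_0$, except for summands attached to times before $t_e-N_0/4$. For these $\sU\le e^{-c_0(t_e-t)/\Lambda}\le e^{-c_0K/4}$. As in Step 1 of the previous proof, they contribute less than any power of $\eps$, even after multiplication by $\Lambda$. Summing \eqref{e:local} over the $\cO(N/N_0)$ values of $T_0$ finishes the proof.
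\end{proof}

\subsection{Proof of Proposition~\ref{p:cond}}

Let $\Xi^\circ_e$ be $\Xi_e$ with $y^\circ$ in place of its rounding. Let $\Psi^\lambda_e$ be one of the following quantities, evaluated on the $\lambda$-orbit:
\[
z(x_K),\qquad \frac{z(x_K)^2}{B},\qquad C+\frac{\Xi_e^\circ}{KA},\qquad \frac{|\Xi_e^\circ|^2}{(KA)^2},\qquad
z^\sharp(x_K)\min\Bigl\{1,\frac1{a_N}\sum_{e<f<e+K}z_f^\sharp\Bigr\}.
\]
In the third we take one component, and choose $C$ to make the quantity nonnegative. For $\lambda=0$ we replace $y^\circ_{e+l}$ by the value $y(x_{l-1})$ for the billiard with piston at $Q_e$. On good orbits this changes $\Xi_e^\circ$ by $\cO(\eps\Delta^2)=\cO(\err)$.

In each case $0\le\Psi\le C\mm$, and $\Psi$ changes by $\cO(\mm\,\err)$ under the maps of Lemma~\ref{l:shadow}. Let $g_e\in[0,1]$ be $\cF_e$-measurable and vanish unless $e$ is alive. These maps preserve $g_e$ and $h_\eps(0)$. Changing variables from $\lambda=0$ to $\lambda=1$ gives
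\[
\EE\sum_eg_e\Psi_e^1\ge\EE\sum_eg_e\Psi_e^0-C\,\EE\sum_eg_e\mm^0\hat\err^0 .
\]
The opposite map gives the same inequality with $0$ and $1$ exchanged. By Lemmas~\ref{l:bad0} and~\ref{l:bad1}, and since the $g_e$ are arbitrary,
\begin{equation}\label{e:comp}
\EE\sum_{e\text{ alive}}\bigl|\EE[\Psi_e^1-\Psi_e^0\mid\cF_e]\bigr|\lesssim N/\Lambda\le\eps^c\sqrt N .
\end{equation}
After the normalizing factors are restored, this error is within the bounds claimed in (a)--(d). The roundings of $y$ and $z$ after $e$ are independent and unbiased, and have bounded variance. They do not affect the first moments. They add $\cO(N)$ in (b) and $\cO(NK)$ to the second moment in (c). So it remains to verify (a)--(d) for the unrounded quantities on the $0$-orbits.

Parts (a) and (b), and the first half of (c), follow from \eqref{e:noise} and \eqref{e:mom}. The second half of (c) follows from \eqref{e:flux} and the last claim of Lemma~\ref{l:mix}.

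For (d), Lemma~\ref{l:bad0} allows us to discard the events with $\hat\err^0=1$. Consider the remaining ones with $u\le\Delta<2u$. The tagged terms $z_f^\sharp$ sum to $\cO(u)$. The untagged terms are bounded by their sum over $[t_e,t_e+Cu]$. That sum does not depend on $x_0$, and by the flux formula its $\mu'$-integral is $\cO(u)$. By Lemma~\ref{l:pair} and its proof, uniformly in $Q_e$,
\[
u\int_{\Delta\ge u}z^\sharp(x_K)\,d\nu\le CKA^{-1/4}.
\]
There are $\cO(|\log\eps|)$ dyadic values of $u$. The total is therefore $\lesssim NA^{-1/4}$, which is $o(N)$. This proves Proposition~\ref{p:cond}, and with it Theorems~\ref{t:size}--\ref{t:long}. \qed

\begin{thebibliography}{99}
\small
\bibitem{Al} D. Aldous, Stopping times and tightness, \emph{Ann. Probab.} 6 (1978), 335--340.
\bibitem{Bl} P. M. Bleher, Statistical properties of two-dimensional periodic Lorentz gas with infinite horizon, \emph{J. Stat. Phys.} 66 (1992), 315--373.
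\bibitem{BOG} R. Brown, E. Ott and C. Grebogi, The goodness of ergodic adiabatic invariants, \emph{J. Stat. Phys.} 49 (1987), 511--550.
\bibitem{CD1} N. Chernov and D. Dolgopyat, Hyperbolic billiards and statistical physics, \emph{Proc. ICM 2006}, vol.~II, 1679--1704.
\bibitem{CD2} N. Chernov and D. Dolgopyat, Brownian Brownian motion I, \emph{Mem. Amer. Math. Soc.} 198 (2009), no.~927.
\bibitem{CD3} N. Chernov and D. Dolgopyat, Anomalous current in periodic Lorentz gases with infinite horizon, \emph{Russian Math. Surveys} 64 (2009), 651--699.
\bibitem{CLS} N. Chernov, J. L. Lebowitz and Ya. G. Sinai, Dynamics of a massive piston in an ideal gas, \emph{Russian Math. Surveys} 57 (2002), 1045--1125.
\bibitem{CM} N. Chernov and R. Markarian, \emph{Chaotic Billiards}, Amer. Math. Soc., 2006.
\bibitem{DZ1} M. F. Demers and H.-K. Zhang, Spectral analysis of the transfer operator for the Lorentz gas, \emph{J. Mod. Dyn.} 5 (2011), 665--709.
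\bibitem{DZ2} M. F. Demers and H.-K. Zhang, A functional analytic approach to perturbations of the Lorentz gas, \emph{Comm. Math. Phys.} 324 (2013), 767--830; arXiv:1210.1261.
\bibitem{Do} D. Dolgopyat, Averaging and invariant measures, \emph{Mosc. Math. J.} 5 (2005), 537--576.
\bibitem{GN} I. V. Gorelyshev and A. I. Neishtadt, On the adiabatic perturbation theory for systems with impacts, \emph{J. Appl. Math. Mech.} 70 (2006), 4--17.
\bibitem{NS} A. I. Neishtadt and Ya. G. Sinai, Adiabatic piston as a dynamical system, \emph{J. Stat. Phys.} 116 (2004), 815--820.
\bibitem{Si} Ya. G. Sinai, Dynamics of a heavy particle surrounded by a finite number of light particles, \emph{Theoret. Math. Phys.} 121 (1999), 1351--1357.
\bibitem{SYZ} M. Stenlund, L.-S. Young and H.-K. Zhang, Dispersing billiards with moving scatterers, \emph{Comm. Math. Phys.} 322 (2013), 909--955.
\bibitem{SV} D. Sz\'asz and T. Varj\'u, Limit laws and recurrence for the planar Lorentz process with infinite horizon, \emph{J. Stat. Phys.} 129 (2007), 59--80.
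\bibitem{W} P. Wright, \emph{Rigorous Results for the Periodic Oscillation of an Adiabatic Piston}, Ph.D. thesis, New York University, 2007; arXiv:0704.0698.
\bibitem{W2} P. Wright, The periodic oscillation of an adiabatic piston in two or three dimensions, \emph{Comm. Math. Phys.} 275 (2007), 553--580.
\end{thebibliography}

\end{document}
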